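\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sch}{\mathcal S}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathcal D}
\newcommand{\Li}{\mathsf L}
\newcommand{\eps}{\varepsilon}
\newcommand{\kk}{\mathbf k}
\newcommand{\one}{\mathbf 1}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Kinetic blocking in one-dimensional particle systems\\ with long-range interactions}
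\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $N$ Newtonian particles on the circle in the mean-field scaling, with a smooth or a Coulomb potential. In dimension one the Balescu--Lenard operator vanishes, and it has been expected since the 1960s that the velocity distribution does not relax on the kinetic time scale $t\sim N$. We prove this for equilibrium fluctuations, which stay frozen for $t\ll N^{9/8}$, and for perturbations of a Maxwellian of size $o(N^{-3/8})$. For a fixed smooth, positive and stable velocity distribution, at any distance from equilibrium, we prove propagation of chaos and Lenard's formula for the density fluctuations for $t\ll N^{5/8}$. The dynamics contains no noise and is not truncated.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Relaxation of one-dimensional systems with long-range interactions}

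An old question in the kinetic theory of plasmas is how long a system with long-range forces takes to reach thermal equilibrium. We study it for the equations
\begin{equation}\label{newton}
\dot x_j=v_j,\qquad \dot v_j=\frac1N\sum_{l\ne j}F(x_j-x_l),\qquad F=-V',\qquad 1\le j\le N,
\end{equation}
with positions on the circle. The potential with Fourier coefficients $\hat V_k=k^{-2}$ gives the sheet model of a plasma, and $V=-\cos x$ gives the Hamiltonian mean field (HMF) model.

In any dimension, a spatially homogeneous state with velocity distribution $f$ is stationary for the Vlasov equation. If it is stable, the theory of Balescu \cite{Ba} and Lenard \cite{Le} predicts that $f$ evolves in the slow time $\tau=t/N$ according to
\begin{equation}\label{BL}
\partial_\tau f=\nabla_v\cdot\int\sum_k \pi\hat V_k^2\,(k\otimes k)\,
\frac{\delta_0(k\cdot(v-w))}{|\eps(k,k\cdot v)|^2}\,(\nabla_v-\nabla_w)\big(f(v)f(w)\big)\ud w,
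\end{equation}
where $\eps$ is the dielectric function. In dimension one the Dirac mass forces $v=w$, and the right-hand side is zero. Each velocity is still expected to change by an amount of order one in a time of order $N$, but the distribution of the velocities should not change. This prediction is called \emph{kinetic blocking}. It goes back to Eldridge and Feix \cite{EF} and to the simulations of Dawson \cite{Da}, and it is the usual explanation of the long-lived quasi-stationary states of the HMF model \cite{BD,Ya}. Formal expansions put the relaxation time at $N^2$ (cf. \cite{FCP}).

The vanishing of \eqref{BL} does not prove the prediction, because \eqref{BL} has not been derived from Newton's equations for $t\sim N$, even after linearization at equilibrium. The rigorous results known to us concern much shorter times. The mean-field limit and its fluctuations on bounded time intervals are due to Braun and Hepp \cite{BH}. For singular forces we refer to \cite{Ha} in dimension one and to \cite{DJ} near equilibrium. Duerinckx \cite{Du} obtained sharp correlation estimates, and consistency with \eqref{BL}, on logarithmic times. Caglioti and Rousset \cite{CR} showed, for smooth potentials, that the system remains near certain nonlinearly stable states up to times $N^{1/8}$. For unstable states the mean-field description can already fail on logarithmic times \cite{HN}.

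Near equilibrium, Duerinckx and Saint-Raymond \cite{DS} justified the Balescu--Lenard correction for $t\sim N^r$ with $r<1/18$. According to \cite{DL}, their method could give at best $r<1/4$. The time $t\sim N$ has been reached for modified systems, namely a truncated hierarchy with added diffusion \cite{DL} and a tagged particle in a gas whose particles do not interact with each other \cite{BL}.

In this paper we prove kinetic blocking for \eqref{newton} near equilibrium. For a test function $\varphi$ put $S_\varphi=\sum_j\varphi(v_j)$. Let the particles be initially independent, with a stable distribution $f$ at distance $\delta\in[N^{-1/2},1]$ from the Maxwellians. We show that for $t\ll\delta^{-1}N^{5/8}$ the system remains chaotic and
\begin{equation}\label{intro}
S_\varphi(t)-S_\varphi(0)=O\big(1+tN^{-5/8}\big)\qquad\text{in probability}.
\end{equation}
The statistical fluctuations of $S_\varphi$ have size $N^{1/2}$. Hence, first, equilibrium fluctuations of the velocity distribution are frozen for $t\ll N^{9/8}$. Second, if $N^{-1/2}\ll\delta\ll N^{-3/8}$, the deviation from equilibrium is visible in a single sample of the system, and it is unchanged at the kinetic time. Third, for fixed $f$ the quasi-stationary state persists for $t\ll N^{5/8}$, under linear stability alone. On the same times we prove that the density fluctuations have the variance predicted by Lenard.

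\subsection{Bogolyubov correlations and almost conserved quantities}

Our starting point is the work of Vel\'azquez and Winter \cite{VW} on the Bogolyubov equation for the two-particle correlation function. They write its solution through a tensor product of one-particle Vlasov propagators, and they construct its steady state by a rigorous version of Lenard's Wiener--Hopf argument. We apply these two ideas to observables, in order to find quantities that are almost conserved by \eqref{newton}.

The time derivative of $S_\varphi$ is a two-particle observable. To cancel it by the derivative of a two-particle correction $Q_\varphi$, we have to solve the adjoint of the steady Bogolyubov equation. After a Wiener--Hopf transformation in each variable, this amounts to dividing a function $p(v)-p(w)$ by $v-w$. The quotient is smooth, and this is where we use the dimension. The derivative of $S_\varphi+Q_\varphi$ is a three-particle observable of size $N^{-1/2}$, which does have resonances. We remove its non-resonant part by a second correction, and are left with an error of size $N^{-5/8}$.

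Under the Gibbs measure, \eqref{intro} now follows from stationarity. Out of equilibrium we choose $\varphi=\psi:=-\log f$. Then $e^{-S_\psi}$ is the initial density and $e^{-S_\psi-Q_\psi}$ is almost invariant. We prove that the quadratic form which governs the fluctuations under this second density is positive. It is in fact dual to the steady covariance of the Bogolyubov theory. After a cut-off, the density can therefore take the place of the Gibbs measure.

Several tools come from other sources. The diagonalization of the one-dimensional Vlasov operator is that of van Kampen \cite{vK}, in the form of an integral transform as in \cite{MP}. The use of approximate integrals together with an invariant measure follows Carati \cite{Ca}. Passing from an almost invariant weighted measure to long-time bounds is familiar from dispersive equations \cite{Bo,Tz}. Lemma \ref{lem:gen} below is a dual form of the hierarchy of linear cumulants in \cite{DS}.

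\subsection{On the range of validity of the results}

The times we reach are much longer than the expected Lyapunov time $N^{1/3}$ of the system (cf. \cite{Fir}). This is possible because we never approximate trajectories.

We do not obtain the conjectured relaxation time $N^2$, and we do not expect the exponent $5/8$ to be optimal. In particular, for a non-Maxwellian $f$ that is independent of $N$ our result stops at $N^{5/8}$, and blocking up to $t\sim N$ remains open in that case.

\section{Preliminaries and main results}

\subsection{Definitions and assumptions}

\begin{notation}
Let $\T=\R/2\pi\Z$, with normalized Haar measure $\mathrm dx$, and let $D=\T\times\R$. We write $z=(x,v)$, $Z=(z_1,\dots,z_N)$ and $\la v\ra=(1+|v|^2)^{1/2}$. The Schwartz space is denoted by $\Sch$. The space $\OO=\OO(\R^n)$ consists of the smooth functions with $|\nabla^jg(v)|\le C_j\la v\ra^{m_j}$ for all $j\ge0$. A subset of $\OO$ is bounded if $C_j$ and $m_j$ can be chosen uniformly.
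\end{notation}

\begin{assumption}[Potential]\label{A1}
The potential $V(x)=\sum_k\hat V_ke^{ikx}$ is real and even, $\hat V_0=0$, and $F=-V'$ is a function of bounded variation. In particular $F$ is bounded and $|\hat V_k|\le Ck^{-2}$.
\end{assumption}

This covers smooth potentials and the Coulomb potential of either sign. The vector field of \eqref{newton} is locally of bounded variation, divergence free and of linear growth. By \cite{Am} it has a flow $Z(t)$, defined for almost every initial datum, which preserves Lebesgue measure. For smooth $V$ this is the classical flow. Let
\[
\Li=\sum_jv_j\partial_{x_j}+\frac1N\sum_{j\ne l}F(x_j-x_l)\partial_{v_j}.
\]
Mollification and preservation of measure show that, for $G\in W^{1,1}_{loc}(D^N)$ and every $t$,
\begin{equation}\label{chain}
G(Z(t))-G(Z(0))=\int_0^t(\Li G)(Z(t'))\ud t'\qquad\text{almost everywhere}.
\end{equation}

The velocity distribution $f$ may depend on $N$. All bounds in the next two assumptions are required to be uniform in $N$.

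\begin{assumption}[Regularity and distance from equilibrium]\label{A2}
The function $f=e^{-\psi}$ is a positive probability density in a bounded subset of $\Sch(\R)$, and
\[
\psi'(v)=\alpha+\beta v+\delta\,\psi_1(v),\qquad N^{-1/2}\le\delta\le1,
\]
where $\alpha,\beta$ are bounded real numbers and $\psi_1$ lies in a bounded subset of $\OO$.
\end{assumption}

\begin{assumption}[Stability]\label{A3}
Put $a_k=\hat V_kf'$. There is $c_0>0$ such that the dielectric function
\[
\eps_k(\zeta)=1-\int\frac{a_k(w)}{w-\zeta}\ud w
\]
satisfies $|\eps_k(\zeta)|\ge c_0$ for $k\in\Z$ and $\im\zeta>0$. For real $v$, $\eps_k(v)$ is the boundary value from above.
\end{assumption}

\begin{remark}
Assumption \ref{A3} is the condition of Penrose \cite{Pe}. Every fixed stable density $0<f\in\Sch$ with $f'/f\in\OO$ is allowed, with $\delta=1$. No symmetry or monotonicity is needed. The Maxwellian $M_\beta(v)=(\beta/2\pi)^{1/2}e^{-\beta v^2/2}$ is stable if $1+\beta\hat V_k>0$ for all $k$. In that case $f=M_\beta(1+\delta g)$ satisfies both assumptions when $g\in C_c^\infty$, $\int gM_\beta=0$ and $\delta$ is small.
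\end{remark}

We put $\nu(\mathrm dz)=f(v)\ud x\ud v$. Unless stated otherwise, $Z(0)$ has the law $\PP=\nu^{\otimes N}$. The norm of $L^p(\nu^{\otimes n})$ is written $\|\cdot\|_p$ for every $n$. Constants may depend on $V$, on the bounds in the assumptions, on exponents and on test functions. They do not depend on $N$, $\delta$ or $t$.

\subsection{Statement of the results}

The first theorem says that an event which is unlikely for independent particles remains unlikely for a long time.

\begin{theorem}[Propagation of chaos]\label{T1}
Let Assumptions \ref{A1}--\ref{A3} hold. There is $q<\infty$ with the following property. For every $\kappa>0$ there are $c,C>0$ and, for large $N$, an event $\Omega_N$ with $\PP(\Omega_N)\ge1-\kappa$, such that
\begin{equation}\label{dom}
\E\big[\one_{\Omega_N}|Y(Z(t))|\big]\le C\|Y\|_q\qquad\text{for }0\le t\le t_N:=c\,\delta^{-1}N^{5/8}
\end{equation}
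and all measurable $Y:D^N\to\mathbb C$. Moreover, for $g\in C^1_c(D)$ and large $N$, with probability at least $1-2\kappa$,
\begin{equation}\label{sup}
\sup_{0\le t\le t_N}\Big|\frac1N\sum_jg(z_j(t))-\int g\ud\nu\Big|\le C_g\sqrt{\frac{\log N}N}.
\end{equation}
\end{theorem}

The next two theorems contain kinetic blocking. We write $S_\varphi(t)=\sum_j\varphi(v_j(t))$ for real $\varphi\in\OO$.

\begin{theorem}[Kinetic blocking]\label{T2}
In the setting of Theorem \ref{T1},
\begin{equation}\label{frozen}
\E\big[\one_{\Omega_N}|S_\varphi(t)-S_\varphi(0)|\big]\le C\big(1+tN^{-5/8}\big),\qquad0\le t\le t_N.
\end{equation}
In particular, let $M_\beta$ be stable and $f=M_\beta(1+\delta g)$, where $g\in C_c^\infty(\R)$, $\int gM_\beta=0$ and $N^{-1/2}\ll\delta\ll N^{-3/8}$. Then for every $\tau\ge0$,
\begin{equation}\label{kin}
\frac1\delta\Big(\frac1NS_\varphi(N\tau)-\int\varphi M_\beta\Big)\longrightarrow\int\varphi\,gM_\beta\qquad\text{in probability}.
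\end{equation}
\end{theorem}

\begin{theorem}[Relaxation time at equilibrium]\label{T3}
Let Assumption \ref{A1} hold and let $f=M_\beta$ be stable. Let $Z(0)$ have the Gibbs law, whose density with respect to $\nu^{\otimes N}$ is proportional to $\exp(-\frac\beta{2N}\sum_{j\ne l}V(x_j-x_l))$. Assume that this density is bounded in $L^p(\nu^{\otimes N})$, uniformly in $N$, for some $p>1$. Then for all $t\ge0$,
\begin{equation}\label{auto}
\Big|\frac1N\operatorname{Cov}\big(S_\varphi(t),S_\varphi(0)\big)-\operatorname{Var}_{M_\beta}(\varphi)\Big|\le C\Big(\frac1N+\frac{t^2}{N^{9/4}}\Big).
\end{equation}
\end{theorem}

\begin{remark}
The normalizing constant of the Gibbs density is at least one, by Jensen's inequality. If $\hat V\ge0$, the density is thus at most $e^{\beta V(0)/2}$, and Theorem \ref{T3} applies at every temperature. This includes the plasma. For $V=-\cos x$ it applies in the whole homogeneous phase $\beta<2$. Indeed, $X=N^{-1/2}\sum_j(\cos x_j,\sin x_j)$ satisfies $\E e^{y\cdot X}\le e^{|y|^2/4}$, and a Gaussian integration in $y$ gives $\E e^{p\beta|X|^2/2}\le(1-p\beta/2)^{-1}$ for $p\beta<2$.
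\end{remark}

Finally, the density fluctuations are those of the steady Bogolyubov correlation.

\begin{theorem}[Lenard's formula]\label{T4}
In the setting of Theorem \ref{T1}, let $k\ne0$, $t\ge0$, $T\ge1$ and $t+T\le t_N$. Then
\[
\E\bigg[\one_{\Omega_N}\bigg|\frac1T\int_t^{t+T}\frac1N\Big|\sum_je^{ikx_j(t')}\Big|^2\ud t'-\int\frac{f(v)}{|\eps_k(v)|^2}\ud v\bigg|\bigg]\le C\big(T^{-1/2}+N^{-1/8}\big).
\]
\end{theorem}

The four theorems are proved in Section \ref{sec:dyn}.

\subsection{Auxiliary results}

For a kernel $h$ on $D^n$, let $E_rh$ be its integral against $\nu$ in the variable $z_r$, and let $\Pi=\prod_r(1-E_r)$. We use the centred sums
\[
I_n(h)=N^{-n/2}\sum_{j_1,\dots,j_n\text{ distinct}}(\Pi h)(z_{j_1},\dots,z_{j_n}),
\]
with $I_0(h)=h$ for a constant $h$. They do not depend on the order of the arguments of $h$.

\begin{lemma}[Moments]\label{lem:mom}
For every even integer $q\ge2$,
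\[
\|I_n(h)\|_q\le C_{n,q}\max_{2\le p\le q}N^{\frac1p-\frac12}\|h\|_p.
\]
\end{lemma}

\begin{proof}
We may assume that $h$ is real and $\Pi h=h$. Expand $\E I_n(h)^q$ and group the terms according to which of the $nq$ indices coincide. This gives a partition of the $nq$ slots. A partition with a singleton contributes zero, and no block has more than $q$ elements. Let $p_m\in[2,q]$ be the size of the largest block that meets the $m$-th factor.

The number $b$ of blocks is the sum over all slots of the reciprocal of the size of their block. There are at most $N^b$ choices of indices, and therefore their number times $N^{-nq/2}$ is at most $\prod_mN^{1/p_m-1/2}$.

For each integration variable, the sum of $1/p_m$ over the factors that depend on it is at most one. Under this condition, Finner's inequality \cite{Fin} on a product of probability spaces bounds the integral of the product by $\prod_m\|h\|_{p_m}$.
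\end{proof}

The linearized Vlasov operator, acting on observables, is
\[
\LL g=v\partial_xg+Kg,\qquad Kg(x)=\int F(y-x)\,\partial_wg(y,w)\,\nu(\mathrm dy\ud w).
\]
On kernels with $n$ variables, $\LL$ denotes the sum of the $n$ copies $v_r\partial_{x_r}+K_r$. It generates the tensor product of the one-particle propagators. We call $h$ \emph{admissible} if $h,\nabla h\in L^p(\nu^{\otimes n})$ for all $p<\infty$. Then $I_n(h)$ lies in $W^{1,p}_{loc}$ for all $p<\infty$, so it is locally bounded and \eqref{chain} applies. We call $h$ \emph{even} if it is invariant under the simultaneous translation, and under the simultaneous reflection, of all positions.

\begin{lemma}[Action of the Liouville operator]\label{lem:gen}
Let $h$ be admissible and $2\le n<N$. For $r\ne s$ put $h_{rs}=F(x_r-x_s)\partial_{v_r}(1-E_s)h$. Then
\begin{equation}\label{gen}
\Li I_n(h)=I_n(\LL h)+\gamma I_{n-2}(\DD h)+N^{-1/2}\big(I_{n+1}(h^+)+I_{n-1}(h^-)\big)+N^{-1}I_n(h^0),
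\end{equation}
where $\gamma=(N-n+1)(N-n+2)/N^2$ and
\begin{align*}
\DD h&=\sum_{r\ne s}E_rE_sh_{rs},& h^+&=\sum_rF(x_r-x_{n+1})\partial_{v_r}h,\\
h^-&=\frac{N-n+1}N\sum_{r\ne s}(E_rh_{rs}+E_sh_{rs}),& h^0&=\sum_{r\ne s}h_{rs}-n\sum_rK_rh.
\end{align*}
Each summand is regarded as a function of its remaining variables. These four kernels depend only on $\nabla_vh$, and their $L^p$ norms are at most $C\|\nabla_vh\|_p$. If $h$ is even, then $\DD h=0$ for $n=2,3$, and $h^-=0$ for $n=2$.
\end{lemma}

\begin{proof}
Put $\xi_j=\delta_{z_j}-\nu$, so that $(\Pi h)(z_{j_1},\dots,z_{j_n})=\int h\prod_r\xi_{j_r}(\mathrm dz_r)$. A derivative in $z_{j_r}$ falls on the $r$-th argument of $h$ and replaces $\xi_{j_r}$ by $\delta_{z_{j_r}}=\xi_{j_r}+\nu$. In the transport term $\nu$ contributes zero, and we obtain $I_n(v_r\partial_{x_r}h)$.

Now consider the force exerted on particle $j_r$ by particle $l$. Suppose first that $l\notin\{j_1,\dots,j_n\}$. Since $F$ has mean zero, $F(x-x_l)=\int F(x-y)\,\xi_l(\mathrm dy\ud w)$. The part $\xi_{j_r}$ gives the $r$-th summand of $N^{-1/2}I_{n+1}(h^+)$. In the part $\nu$ the index $j_r$ takes $N-n$ values, which gives $(1-n/N)I_n(K_rh)$.

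If $l=j_s$, we integrate $N^{-1}h_{rs}$ against $(\xi_{j_r}+\nu)\otimes(\xi_{j_s}+\nu)$ and the remaining $\xi$'s. Expanding the product and counting the free indices gives the other terms of \eqref{gen}.

The bounds hold because $F$ is bounded. If $h$ is even, then $h_{rs}$ and its partial integrals are translation invariant and change sign under reflection. A kernel with these two properties and at most one variable is zero.
\end{proof}

We also need the Fuk--Nagaev inequality of Einmahl and Li \cite{EL}, in the following special case. Let $Y_j$ be independent, identically distributed, centred vectors in a separable real Hilbert space, with $\E\la u,Y_1\ra^2\le\|u\|^2$ for all $u$. Put $X=N^{-1/2}\sum_{j\le N}Y_j$. Then for $r>2$ and $\epsilon,y>0$,
\begin{equation}\label{FN}
\PP\big(\|X\|\ge2\E\|X\|+y\big)\le e^{-y^2/(2+\epsilon)}+C_{r,\epsilon}\,N^{1-r/2}y^{-r}\,\E\|Y_1\|^r.
\end{equation}

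\subsection{The Wiener--Hopf representation of the Vlasov operator}

Let
\[
P[g](v)=\operatorname{p.v.}\int\frac{g(w)}{w-v}\ud w,\qquad P^\pm[g]=P[g]\pm i\pi g.
\]
We recall some classical facts. The operator $P$ is antisymmetric and bounded on $L^p(\R)$ for $1<p<\infty$. For $g\in L^2$, the functions $P^\pm[g]$ are the boundary values of the Cauchy integral of $g$. They are the unique elements $U^\pm$ of the Hardy spaces $H^2_\pm$ of the two half-planes with $U^+-U^-=2\pi ig$. In particular $\re U=P[\im U]/\pi$ for $U\in H^2_+$. The product of two functions in $H^2_+$ has integral zero. For $g\in\Sch$ the Cauchy integral and all its derivatives are bounded. Taking $U=P^+[g]^2$ with $g\in\Sch$ real gives Cotlar's identity
\begin{equation}\label{cotlar}
P[g]^2-\pi^2g^2=2P\big[gP[g]\big].
\end{equation}

Since $F=-\sum_kik\hat V_ke^{ikx}$, an integration by parts yields
\[
\LL\big(g(v)e^{ikx}\big)=ik\,(A_kg)(v)\,e^{ikx},\qquad A_kg=vg-\int a_kg.
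\]

\begin{definition}
For real $a\in\Sch$ and $g\in\OO$ let
\begin{equation}\label{Da}
D_ag(v)=\int\frac{g(w)-g(v)}{w-v}\,a(w)\ud w=P[ag]-gP[a]=P^\pm[ag]-gP^\pm[a].
\end{equation}
We put $T_k=1+D_{a_k}$ and $b_k=-a_k/|\eps_k|^2$. For $\kk\in\Z^n$ we put $T_\kk=T_{k_1}\otimes\dots\otimes T_{k_n}$. For $\ell\ge0$ we write $|g|_{p,\ell}=\|g\prod_r\la v_r\ra^{-\ell}\|_{L^p(\R^n)}$.
\end{definition}

The operators $T_k$ are real, $T_{-k}=T_k$ and $T_0=1$.

\begin{lemma}\label{lem:WH}
The operator $T_k$ is invertible on $\OO$, with $T_k^{-1}=1+D_{b_k}$, and $1/\eps_k=1-P^+[b_k]$. It leaves affine functions unchanged. For $g\in\OO(\R^n)$,
\begin{equation}\label{diag}
\LL\big(g\,e^{i\kk\cdot x}\big)=\big(T_\kk^{-1}(i\kk\cdot v)T_\kk g\big)\,e^{i\kk\cdot x}.
\end{equation}
Uniformly in $\kk$, the operators $T_\kk^{\pm1}$ map bounded subsets of $\OO$ to bounded subsets. For $1<p<\infty$ they are uniformly bounded in each of the norms $|g|_{p,\ell}$ and $|g|_{p,\ell}+|\nabla g|_{p,\ell}$.
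\end{lemma}

\begin{proof}
We drop the index $k$ and put $\eps^\pm=1-P^\pm[a]$, so that $\eps^+=\eps$ and $\eps^-=\bar\eps$. By Assumption \ref{A3}, $a$ and $b$ lie in a bounded subset of $\Sch$, and $1/\eps^\pm-1\in H^2_\pm$. Since $1/\eps^+-1/\eps^-=-2\pi ib$, we get $1/\eps^\pm=1-P^\pm[b]$. By \eqref{Da},
\[
\frac{Tg}{\eps^\pm}=g+U^\pm,\qquad U^\pm=\frac{P^\pm[ag]}{\eps^\pm}\in H^2_\pm.
\]
Subtraction gives $U^+-U^-=-2\pi i\,bTg$, and hence $U^+=-P^+[bTg]$. Therefore
\[
g=Tg/\eps^++P^+[bTg]=(1+D_b)Tg.
\]
Exchanging $(a,\eps)$ and $(b,1/\eps)$ shows that $T(1+D_b)=1$ as well.

From the definition, $T1=1$ and $T(vg)=vTg+\int ag$. This gives $TA=vT$, and thus \eqref{diag}. It also gives $Tv=v$, because $\int a=0$.

The bounds in $\OO$ follow by writing the difference quotient as $\int_0^1g'(v+s(w-v))\ud s$. For the weighted bounds we use that $P[a]$ is bounded, that $\|P[ag]\|_{L^p}\le C\|ag\|_{L^p}\le C|g|_{p,\ell}$, and that $(D_ag)'=D_ag'+D_{a'}g$. The same applies to $b$, and to each variable in turn.
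\end{proof}

The transposed operators act on $\Sch$ by
\begin{equation}\label{transp}
T_k^*u=u\re\eps_k-a_kP[u],\qquad (T_k^{-1})^*u=\frac{u\re\eps_k+a_kP[u]}{|\eps_k|^2}.
\end{equation}

\section{Almost conserved quantities}

In this section we construct the two corrections to $S_\varphi$. Assumptions \ref{A1}--\ref{A3} are in force, and all estimates are uniform for real $\varphi$ with $\varphi'$ in a bounded subset of $\OO$.

\begin{theorem}[Almost conserved quantities]\label{thm:inv}
There are admissible kernels $W$ on $D^2$ and $h$ on $D^3$ such that
\[
Q_\varphi=\tfrac12I_2(W),\quad \Phi_\varphi=N^{-1/2}I_3(h),\quad
R^0_\varphi=\Li(S_\varphi+Q_\varphi),\quad R_\varphi=R^0_\varphi+\Li\Phi_\varphi
\]
are real and satisfy, for every $q<\infty$, the bound $\|Q_\varphi\|_q+\|\Li Q_\varphi\|_q\le C$ and
\begin{equation}\label{inv}
\|\Phi_\varphi\|_q\le CN^{-3/8},\qquad\|R^0_\varphi\|_q\le CN^{-1/2},\qquad\|R_\varphi\|_q\le CN^{-5/8}.
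\end{equation}
For $\varphi=\psi$, the three bounds in \eqref{inv} hold with an additional factor $\delta$.
\end{theorem}

\subsection{The two-particle correction}

We define
\begin{equation}\label{W}
\tilde W_k(v,w)=\hat V_k\,\frac{(T_k\varphi')(v)-(T_k\varphi')(w)}{v-w},\qquad W_k=(T_k^{-1}\otimes T_k^{-1})\tilde W_k,
\end{equation}
and $W(z_1,z_2)=\sum_{k\ne0}W_k(v_1,v_2)e^{ik(x_1-x_2)}$. By Lemma \ref{lem:WH}, the functions $k^2\tilde W_k$ and $k^2W_k$ lie in a bounded subset of $\OO(\R^2)$. They are real, symmetric in $(v,w)$ and even in $k$. So $W$ is real, symmetric and even, and $\Pi W=W$.

For $2\le p<\infty$, the inequalities of Hausdorff--Young and Minkowski and the decay of $f$ give
\begin{equation}\label{HY}
\Big\|\sum_\kk g_\kk(v)e^{i\kk\cdot x}\Big\|_p\le C\Big(\sum_\kk|g_\kk|_{p,\ell}^{p'}\Big)^{1/p'},\qquad p'=\frac p{p-1}.
\end{equation}
The coefficients of $\nabla_xW$ are of order $1/|k|$, so $W$ is admissible.

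\begin{lemma}\label{lem:two}
Let $B(z_1,z_2,z_3)=F(x_1-x_3)\,\partial_{v_1}W(z_1,z_2)$. Then
\begin{equation}\label{R0}
R^0_\varphi=N^{-1/2}I_3(B)+\tfrac12N^{-1}I_2(W^0),
\end{equation}
with $W^0$ as in Lemma \ref{lem:gen}. If $\varphi'$ is affine, then $\nabla_vW=0$.
\end{lemma}

\begin{proof}
By \eqref{diag} with $\kk=(k,-k)$, and because $T_k^{-1}1=1$, the $k$-th coefficient of $\LL W$ is $ik\hat V_k(\varphi'(v_1)-\varphi'(v_2))$. Thus $W$ solves the adjoint Bogolyubov equation
\[
\LL W=-F(x_1-x_2)\big(\varphi'(v_1)-\varphi'(v_2)\big).
\]
Since $F$ is odd, it follows that
\begin{equation}\label{LS}
\Li S_\varphi=\frac1N\sum_{j\ne l}F(x_j-x_l)\varphi'(v_j)=-\tfrac12I_2(\LL W).
\end{equation}
We now apply Lemma \ref{lem:gen}. The terms $\DD W$ and $W^-$ vanish since $W$ is even, and $I_3(W^+)=2I_3(B)$ since $W$ is symmetric. This proves \eqref{R0}. If $\varphi'=\alpha+\beta v$, then $T_k\varphi'=\varphi'$, and hence $W=\beta V(x_1-x_2)$.
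\end{proof}

For $\varphi=v^2/2$, the quantity $S_\varphi+Q_\varphi$ is exactly the energy.

\subsection{The three-particle correction}

For three particles the right-hand side need not vanish on the resonant planes $\kk\cdot v=0$. We therefore solve the corresponding equation only outside a layer of width $\eta$.

\begin{lemma}\label{lem:res}
Let $B=\sum_{\kk\in\Z^n\setminus\{0\}}\gamma_\kk g_\kk(v)e^{i\kk\cdot x}$, where the $g_\kk$ lie in a bounded subset of $\OO(\R^n)$ and $\sum_\kk|\gamma_\kk|^r\le C_r$ for every $r>1$. For $0<\eta\le1$ put $\omega=\kk/|\kk|$ and
\begin{equation}\label{h}
h=\sum_\kk\frac{i\gamma_\kk}{|\kk|}\Big(T_\kk^{-1}\frac{\omega\cdot v}{\eta^2+(\omega\cdot v)^2}\,T_\kk g_\kk\Big)e^{i\kk\cdot x}.
\end{equation}
Then $h$ is admissible. If $N\eta\ge1$, then for every $q<\infty$,
\begin{align}
\|I_n(h)\|_q&\le C\eta^{-1/2},\label{res1}\\
\|\Li I_n(h)+I_n(B)-\gamma I_{n-2}(\DD h)\|_q&\le C\big(\eta^{1/2}+N^{-1/2}\eta^{-3/2}\big),\label{res2}
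\end{align}
where $\gamma$ is the constant in Lemma \ref{lem:gen}.
\end{lemma}

\begin{proof}
By \eqref{diag},
\[
\LL h+B=\sum_\kk\gamma_\kk\Big(T_\kk^{-1}\frac{\eta^2}{\eta^2+(\omega\cdot v)^2}\,T_\kk g_\kk\Big)e^{i\kk\cdot x}.
\]
Choose $\ell$ such that $|T_\kk g_\kk|+|\nabla T_\kk g_\kk|\le C\la v\ra^{\ell-n}$ for all $\kk$. Let $2\le p<\infty$. Integrating first over the planes orthogonal to $\omega$, we find for any function $m$ on $\R$
\[
|m(\omega\cdot v)T_\kk g_\kk|_{p,\ell}+|m(\omega\cdot v)\nabla T_\kk g_\kk|_{p,\ell}\le C\|m\|_{L^p(\R)}.
\]
The $L^p(\R)$ norms of $\eta^2/(\eta^2+y^2)$, of $y/(\eta^2+y^2)$ and of the derivative of the latter are constant multiples of $\eta^{1/p}$, $\eta^{1/p-1}$ and $\eta^{1/p-2}$. Hence Lemma \ref{lem:WH} and \eqref{HY} give
\[
\|\LL h+B\|_p\le C\eta^{1/p},\qquad\|h\|_p+\|\nabla_xh\|_p\le C\eta^{1/p-1},\qquad\|\nabla_vh\|_p\le C\eta^{1/p-2}.
\]
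For $N\eta\ge1$ we have $N^{1/p-1/2}\eta^{1/p}\le\eta^{1/2}$. Lemma \ref{lem:mom} now gives \eqref{res1} and $\|I_n(\LL h+B)\|_q\le C\eta^{1/2}$. It also bounds $I_{n+1}(h^+)$, $I_{n-1}(h^-)$ and $I_n(h^0)$ by $C\eta^{-3/2}$ in $L^q$. Inserting these bounds in \eqref{gen} proves \eqref{res2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inv}]
The bounds on $Q_\varphi$, $R^0_\varphi$ and $\Li Q_\varphi=R^0_\varphi-\Li S_\varphi$ follow from Lemma \ref{lem:mom}, \eqref{R0} and \eqref{LS}. The kernel of Lemma \ref{lem:two} is
\[
B=\sum_{k,l\ne0}(-il\hat V_l)\,\partial_{v_1}W_k(v_1,v_2)\,e^{i(k+l)x_1-ikx_2-ilx_3}.
\]
It satisfies the hypotheses of Lemma \ref{lem:res}, with $\kk=(k+l,-k,-l)$ and $|\gamma_\kk|\le C|l|^{-1}k^{-2}$. Let $h$ be given by \eqref{h} with $\eta=N^{-1/4}$. The Fourier coefficients of $B$ are imaginary and odd in $\kk$, so those of $h$ are real and even in $\kk$. Thus $h$ is real and even, and $\DD h=0$. By \eqref{res1}, \eqref{res2} and \eqref{R0},
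\[
\|\Phi_\varphi\|_q\le CN^{-1/2}\eta^{-1/2},\qquad
\|R_\varphi\|_q\le C\big(N^{-1/2}\eta^{1/2}+N^{-1}\eta^{-3/2}+N^{-1}\big).
\]
This is \eqref{inv}.

For given $f$, the quantities $\Phi_\varphi$, $R^0_\varphi$ and $R_\varphi$ are linear in $\nabla_vW$, which is linear in $\varphi'$ and vanishes when $\varphi'$ is affine. For $\varphi'=\alpha+\beta v+\delta\psi_1$ they are therefore $\delta$ times the quantities belonging to $\varphi'=\psi_1$.
\end{proof}

\section{Stability of the homogeneous state under the Newtonian evolution}\label{sec:dyn}

In Subsections \ref{sub:pos} and \ref{sub:chaos} we take $\varphi=\psi$ and drop this index from $Q$, $\Phi$, $R^0$ and $R$.

\subsection{Positivity of the two-particle weight}\label{sub:pos}

The correction $Q$ is of order one, so it is not obvious that $e^{-Q}$ is an acceptable weight. This will follow from the stability of $f$, through an exact identity.

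\begin{lemma}\label{lem:pos}
There is $\sigma\in(0,1)$ such that for all real $g\in L^2(\nu)$,
\[
\iint W(z,z')g(z)g(z')\,\nu(\mathrm dz)\nu(\mathrm dz')\ge-\sigma\|g\|_2^2.
\]
\end{lemma}

\begin{proof}
By Parseval's identity and density, it suffices to prove the corresponding bound for each $W_k$ and real $g\in C_c^\infty(\R)$, uniformly in $k$. We drop the index $k$ from $a$, $\eps$ and $T$. Put $u=fg$ and $\rho=(T^{-1})^*u$. Since $a/f\in\OO$, formula \eqref{transp} shows that $\rho/f\in\OO$, so all integrals below converge. We claim that
\begin{equation}\label{ident}
\int\frac{u^2}f+\mathcal W=\int\frac{|\eps|^2\rho^2}f,\qquad
\mathcal W:=\iint W_k\,u\otimes u=\iint\tilde W_k\,\rho\otimes\rho.
\end{equation}
Indeed, $u=\rho\re\eps-aP[\rho]$, and so
\[
\int\frac{u^2}f=\int\frac{(\re\eps)^2\rho^2}f-2\int\frac af(\re\eps)\,\rho P[\rho]+\int\frac{a^2}fP[\rho]^2.
\]
On the other hand $\hat V_k\psi'=-a/f$ and $T(a/f)=(a/f)\re\eps+P[a^2/f]$. By \eqref{W} and the antisymmetry of $P$,
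\[
\mathcal W=2\int T(a/f)\,\rho P[\rho]=2\int\frac af(\re\eps)\,\rho P[\rho]-2\int\frac{a^2}fP\big[\rho P[\rho]\big].
\]
We add the two formulas and use \eqref{cotlar} and $|\eps|^2=(\re\eps)^2+\pi^2a^2$. This proves \eqref{ident}.

The functions $\tilde W_k$ are bounded in $L^2(f\otimes f)$. The Cauchy--Schwarz inequality, Assumption \ref{A3} and \eqref{ident} give
\[
-\mathcal W\le C\int\frac{\rho^2}f\le C_1\Big(\int g^2f+\mathcal W\Big).
\]
The lemma follows with $\sigma=C_1/(1+C_1)$.
\end{proof}

\begin{remark}
The quadratic form dual to \eqref{ident} is $g\mapsto\int|T_kg|^2f/|\eps_k|^2$. This is the one-dimensional counterpart of the steady covariance found in \cite{Le,VW}.
\end{remark}

\begin{lemma}[Lower tail]\label{lem:tail}
There is $p>1$ such that for every $m>0$ and all $y\ge0$,
\[
\PP(Q\le-y)\le Ce^{-py}+C_mN^{-m}.
\]
\end{lemma}

\begin{proof}
We first write $W$ as a bounded quadratic form on a Hilbert space. Let $\theta_v(u)=e^{u-v}\one_{u<v}$, so that $g(v)=\int\theta_v(g+g')$ for $g\in C^1_b(\R)$. For large $\ell$ the symmetric kernels
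\[
\Gamma_k=(1+\partial_v)(1+\partial_w)\big(k^2\la v\ra^{-\ell}\la w\ra^{-\ell}W_k\big)
\]
are bounded in $L^2(\R^2)$, uniformly in $k$. On $\mathcal H=\bigoplus_{k\ge1}L^2(\R;\R^2)$ let $\Gamma$ be the bounded self-adjoint operator that acts by the kernel $\Gamma_k$ on the $k$-th summand. Put
\[
\Lambda(x,v)=\sqrt2\,\la v\ra^\ell\big(k^{-1}(\cos kx,\sin kx)\,\theta_v\big)_{k\ge1}\in\mathcal H.
\]
Then $W(z,z')=\la\Lambda(z),\Gamma\Lambda(z')\ra$, $\|\Lambda(z)\|\le C\la v\ra^\ell$ and $\int\Lambda\ud\nu=0$.

Let $\Sigma$ be the covariance operator of $\Lambda$ under $\nu$. Lemma \ref{lem:pos} with $g=\la u,\Lambda\ra$ gives $\la\Sigma u,\Gamma\Sigma u\ra\ge-\sigma\la u,\Sigma u\ra$. Hence $\Sigma^{1/2}\Gamma\Sigma^{1/2}\ge-\sigma$. Fix $\sigma'\in(\sigma,1)$. Since $\|(\Sigma+\lambda)^{1/2}-\Sigma^{1/2}\|\le\lambda^{1/2}$, and $\Sigma$ and $\Gamma$ are uniformly bounded, there is $\lambda>0$, independent of $N$, with
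\[
(\Sigma+\lambda)^{1/2}\Gamma(\Sigma+\lambda)^{1/2}\ge-\sigma'.
\]
The vectors $Y_j=(\Sigma+\lambda)^{-1/2}\Lambda(z_j)$ are centred, have covariance at most one, and have bounded moments of all orders. With $X=N^{-1/2}\sum_jY_j$ we obtain
\[
-2Q\le\sigma'\|X\|^2+\frac1N\sum_jW(z_j,z_j).
\]
By Lemma \ref{lem:mom} with $n=1$, the last average exceeds a suitable constant $C_0$ with probability at most $C_mN^{-m}$. Otherwise $Q\le-y$ implies $\|X\|^2\ge(2y-C_0)/\sigma'$. Since $\E\|X\|\le C$, inequality \eqref{FN} with small $\epsilon$ and large $r$ proves the claim for any $p\in(1,1/\sigma')$ and large $y$. For bounded $y$ it is trivial.
\end{proof}

\subsection{Propagation of chaos}\label{sub:chaos}

\begin{proof}[Proof of Theorem \ref{T1}]
Take $p$ from Lemma \ref{lem:tail}, fix $p_0\in(1,p)$, and let $q=2p_0/(p_0-1)$. Define $A$ by $e^{-(p/p_0-1)A}=N^{-2}$. Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and equal to $1$ on $[1,\infty)$. The density of $\PP$ is $e^{-S_\psi}$. We put
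\[
J=e^{-Q}\chi(Q+A),\qquad G=e^{-S_\psi}J\,(1-\Phi).
\]
Since $A$ is a fixed multiple of $\log N$, Lemma \ref{lem:tail} with large $m$ gives $\PP(Q\le-y)\le Ce^{-py}$ for $0\le y\le A$. Consequently
\[
\|J\|_{p_0}\le C,\qquad\|e^{-Q}\chi'(Q+A)\|_{p_0}\le Ce^{A-pA/p_0}=CN^{-2}.
\]
The function $G$ lies in $W^{1,1}_{loc}$, and the definitions of $R^0$ and $R$ give
\[
\Li G=e^{-S_\psi}\Big(J\,(\Phi R^0-R)+e^{-Q}\chi'(Q+A)(1-\Phi)\,\Li Q\Big).
\]
By H\"older's inequality, Theorem \ref{thm:inv} and $N^{-1/2}\le\delta\le1$,
\begin{equation}\label{LG}
\int_{D^N}|\Li G|\ud Z\le C\big(\delta^2N^{-7/8}+\delta N^{-5/8}+N^{-2}\big)\le C\delta N^{-5/8}.
\end{equation}

For $\lambda>2$ let $\Omega_N$ be the set of initial data for which
\begin{equation}\label{Omega}
G(Z(0))\ge\frac{e^{-S_\psi(0)}}\lambda\qquad\text{and}\qquad\int_0^{t_N}|\Li G(Z(t))|\ud t\le\frac{e^{-S_\psi(0)}}{2\lambda}.
\end{equation}
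The first condition holds if $|\Phi|\le1/2$ and $|Q|\le\min\{\log(\lambda/2),A-1\}$. By Theorem \ref{thm:inv} we can fix $\lambda$ such that it fails with probability at most $\kappa/2$ for large $N$.

Where the second condition fails, the density of $\PP$ is at most $2\lambda\int_0^{t_N}|\Li G(Z(t))|\ud t$. The flow preserves Lebesgue measure, so by \eqref{LG} this has probability at most $2C\lambda t_N\delta N^{-5/8}=2C\lambda c$. We choose $c$ so that this is at most $\kappa/2$.

Let $0\le t\le t_N$. By \eqref{chain} and \eqref{Omega}, we have $e^{-S_\psi(0)}\le2\lambda G(Z(t))$ almost everywhere on $\Omega_N$. Using the preservation of Lebesgue measure once more,
\[
\E\big[\one_{\Omega_N}|Y(Z(t))|\big]\le2\lambda\int|G|\,|Y|\ud Z\le2\lambda\|J\|_{p_0}\|1-\Phi\|_q\|Y\|_q.
\]
This proves \eqref{dom}.

For \eqref{sup}, let $Y$ be the indicator of the set where $|N^{-1}\sum_jg(z_j)-\int g\ud\nu|>C'(\log N/N)^{1/2}$. If $C'$ is large, Hoeffding's inequality gives $\|Y\|_q\le CN^{-3}$. We apply \eqref{dom} at the $O(N^2)$ points of a grid of mesh $N^{-1/2}$ in $[0,t_N]$. Between grid points the empirical average changes by $O(N^{-1/2})$, because $F$, $\partial_vg$ and $v\partial_xg$ are bounded.
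\end{proof}

\subsection{Freezing of the velocity distribution}

By \eqref{chain} and Theorem \ref{thm:inv}, for real $\varphi\in\OO$,
\begin{equation}\label{incr}
S_\varphi(t)-S_\varphi(0)=(Q_\varphi+\Phi_\varphi)(Z(0))-(Q_\varphi+\Phi_\varphi)(Z(t))+\int_0^tR_\varphi(Z(t'))\ud t'.
\end{equation}

\begin{proof}[Proof of Theorem \ref{T2}]
Applying \eqref{dom} and Theorem \ref{thm:inv} to each term of \eqref{incr} gives \eqref{frozen}. In the setting of \eqref{kin} we have $N\tau\le t_N$ for large $N$, because $\delta\ll N^{-3/8}$. Hence
\[
\frac1{\delta N}\,\E\big[\one_{\Omega_N}|S_\varphi(N\tau)-S_\varphi(0)|\big]\le C\,\frac{1+\tau N^{3/8}}{\delta N}\longrightarrow0.
\]
At $\tau=0$, the left-hand side of \eqref{kin} has mean $\int\varphi gM_\beta$ and variance $O(\delta^{-2}N^{-1})=o(1)$. Since $\kappa$ is arbitrary, \eqref{kin} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
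Write $\|\cdot\|_*$ for the $L^2$ norm of the Gibbs measure. This measure is invariant, and H\"older's inequality gives $\|Y\|_*\le C\|Y\|_{2p/(p-1)}$. So \eqref{incr} and Theorem \ref{thm:inv} give
\[
\|S_\varphi(t)-S_\varphi(0)\|_*\le C\big(1+tN^{-5/8}\big)\qquad\text{for all }t\ge0.
\]
Under the Gibbs measure the velocities are independent with law $M_\beta$. By stationarity,
\[
\operatorname{Cov}\big(S_\varphi(t),S_\varphi(0)\big)=N\operatorname{Var}_{M_\beta}(\varphi)-\tfrac12\|S_\varphi(t)-S_\varphi(0)\|_*^2,
\]
which proves \eqref{auto}.
\end{proof}

\subsection{Stability of the density fluctuations}

\begin{proof}[Proof of Theorem \ref{T4}]
We apply Lemma \ref{lem:res} with $n=2$ and $B=e^{ik(x_1-x_2)}$, for which
\[
I_2(B)=\frac1N\Big|\sum_je^{ikx_j}\Big|^2-1.
\]
Formula \eqref{h} becomes
\[
h=h_k(v_1,v_2)\,e^{ik(x_1-x_2)},\qquad h_k=\frac ik\,(T_k^{-1}\otimes T_k^{-1})\frac{v-w}{2\eta^2+(v-w)^2}.
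\]
This time the constant $\DD h$ need not vanish. An integration by parts gives
\[
\DD h=\iint F(x_1-x_2)(\partial_{v_1}-\partial_{v_2})h\ud\nu\ud\nu=-ik\iint h_k\,(a_k\otimes f-f\otimes a_k).
\]
Put $U=P^+[f]/\eps_k$ and $H=1/\eps_k-1=-P^+[b_k]$. Both belong to $H^2_+$. By \eqref{transp} and $\re\eps_k=1-P[a_k]$,
\[
(T_k^{-1})^*a_k=-b_k,\qquad\rho:=(T_k^{-1})^*f=\frac{\im U}\pi,\qquad\int\rho=\int f=1.
\]
Since $H'$ is bounded on the upper half-plane, we obtain
\[
\DD h=-2\iint\frac{(v-w)\,b_k(v)\rho(w)}{2\eta^2+(v-w)^2}\ud v\ud w
=2\int\rho(w)\re H(w+i\sqrt2\eta)\ud w=2\int\rho\re H+O(\eta).
\]
Moreover $\int UH=0$, and so
\[
2\int\rho\re H=\frac1\pi\int\im(U\bar H)=\frac1\pi\int\Big(\frac{\im P^+[f]}{|\eps_k|^2}-\im U\Big)=\int\frac f{|\eps_k|^2}-1.
\]
For $n=2$ we have $\gamma=1-1/N$. Thus \eqref{res2} gives, for $N^{-1}\le\eta\le1$,
\[
\bigg\|\frac1N\Big|\sum_je^{ikx_j}\Big|^2-\int\frac f{|\eps_k|^2}+\Li I_2(h)\bigg\|_q\le C\big(\eta^{1/2}+N^{-1/2}\eta^{-3/2}\big).
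\]
We average along the flow over $[t,t+T]$ and use \eqref{dom}. By \eqref{chain} and \eqref{res1}, the term $\Li I_2(h)$ contributes at most $CT^{-1}\eta^{-1/2}$. The choice $\eta=\max\{T^{-1},N^{-1/4}\}$ completes the proof.
\end{proof}

\end{document}
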